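\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
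\renewcommand{\AA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\un}{\mathbf{n}}
\newcommand{\lo}{\bar{\mathbf{n}}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\title[Triple products in cyclotomic towers]{Non-vanishing of symmetric cube and triple product $L$-functions in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Rohrlich's non-vanishing theorem for certain $L$-functions of degrees $4$, $6$ and $8$ whose only critical value is the central one. Given three weight $2$ newforms which are ordinary, residually irreducible and mutually congruent at a prime above $3$, we show that their triple product $L$-function has non-zero central value for all but finitely many twists of $2$-power or $3$-power conductor. In particular, this holds for the symmetric cube of any elliptic curve over $\QQ$ with good ordinary reduction at $3$ and no rational $3$-isogeny. The proof rests on a congruence modulo $3$ between an Eisenstein series on $\GSp_6$ and a product of two Eisenstein series of weight one.
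\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $E$ be an elliptic curve over $\QQ$ and $p$ a prime. A theorem of Rohrlich \cite{Roh} asserts that $L(E\otimes\chi,1)\ne0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor. This is how one knows that the $p$-adic $L$-function of $E$ is not identically zero, and so it underlies most of the cyclotomic Iwasawa theory of $E$.

The same statement is expected for $L$-functions of higher degree, and it has been needed since the first constructions of $p$-adic $L$-functions for $\GL_{2n}$ \cite{AG}. If there is a critical value away from the centre, then one can start from the non-vanishing of this value and reach the centre by $p$-adic interpolation, as in \cite{DJR}. However, the symmetric cube of an elliptic curve, and the tensor product of three elliptic curves, have \emph{only} the central critical value.

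For such $L$-functions the problem lies beyond the known methods of averaging. Luo \cite{Luo} found infinitely many non-vanishing twists in degree $3$, and Radziwi\l\l\ and Yang \cite{RY} did so in degree $4$. The latter result requires an average over the modulus, so it gives no information about powers of a fixed prime. In degrees above $4$, the existence of even one non-vanishing Dirichlet twist is an open problem in general.

\subsection{Our results}

In this paper we prove the full analogue of Rohrlich's theorem, at the primes $2$ and $3$, for a class of $L$-functions of degrees $4$, $6$ and $8$. We fix an isomorphism $\CC\cong\overline{\QQ}_3$. Let $f_1,f_2,f_3$ be normalised newforms of weight $2$, trivial character and levels $N_1,N_2,N_3$, not necessarily distinct. We impose the following condition throughout.

\begin{hypothesis}\label{hyp}
\
\begin{enumerate}[(i)]
\item For each $i$, we have $3\nmid N_i$, and $a_3(f_i)$ is a $3$-adic unit.
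\item The Galois representations over $\overline{\FF}_3$ attached to the $f_i$ are irreducible and mutually isomorphic.
\end{enumerate}
\end{hypothesis}

We normalise the triple product $L$-function so that its centre of symmetry is $s=2$.

\begin{ltheorem}\label{thm:A}
Let $p=2$ or $3$, and let $\chi_0$ be any Dirichlet character. Then
\[ L(f_1\times f_2\times f_3\otimes\chi_0\chi,\,2)\ne0 \]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{ltheorem}

There is no condition on root numbers, or on the primes of bad reduction other than $3$. When the three forms are equal the congruence is automatic, and we obtain the following.

\begin{ltheorem}\label{thm:B}
Let $E/\QQ$ be an elliptic curve with good ordinary reduction at $3$ and no rational $3$-isogeny. Let $p=2$ or $3$, and let $\chi_0$ be any Dirichlet character. Then
\[ L(\Sym^3E\otimes\chi_0\chi,\,2)\ne0 \]
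for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{ltheorem}

Taking $f_1=f_2$ gives the same conclusion for the degree $6$ $L$-function of $\Sym^2f_1\times f_3$. Examples in degree $8$ are also plentiful. The curves with the same $3$-torsion as a given $E$ include a non-isotrivial family over $\mathbf{P}^1$, whose members $3$-adically close to $E$ are ordinary if $E$ is. Any three of these which are non-CM and pairwise non-isogenous over $\overline{\QQ}$ give an irreducible $8$-dimensional Galois representation. For semistable elliptic curves satisfying Hypothesis \ref{hyp}, Theorem \ref{thm:A} shows that the cyclotomic $3$-adic triple product $L$-function of Hsieh and Yamana \cite{HY} is not identically zero.

Both theorems follow from a criterion which is valid for characters of any conductor (Theorem \ref{thm:criterion}). We do \textbf{not} prove them for $p\ge5$. For these primes the criterion reduces the problem to an open question about $\GL_2$; see Remark \ref{rmk:largep}.

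\subsection{Outline of the argument}

If $\bar\rho$ is a $2$-dimensional representation in characteristic $3$, then $\bar\rho^{\otimes3}$ is built from the Frobenius twist of $\bar\rho$ and three copies of $\bar\rho\otimes\det\bar\rho$. So one might hope that the triple product $L$-value is congruent to the cube of a product of two $\GL_2$ $L$-values. We shall obtain such a congruence from the kernels of two integral formulae.

The first step, in \S\ref{sect:functional}, is to attach to each $f_i$ a linear functional $\cL_{f_i}$ on weight $2$ forms which is integral on $q$-expansions. These three functionals are proportional modulo the maximal ideal. In \S\ref{sect:rankin} we show that the value of $\cL_{f_i}$ on a suitable product $G$ of two weight one Eisenstein series is a product of two twisted $L$-values of $f_i$. In \S\ref{sect:garrett} we recall Garrett's formula, by which the triple product $L$-value is non-zero as soon as $\cL_{f_1}\otimes\cL_{f_2}\otimes\cL_{f_3}$ is non-zero on the restriction $F$ of a Siegel Eisenstein series.

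The main new step is in \S\ref{sect:congruence}. We choose $F$ to be invariant under cyclic permutation of its three variables, in such a way that its $(n,n,n)$-th coefficient is congruent to the cube of the $n$-th coefficient of $G$. Free orbits of $\ZZ/3$ contribute nothing modulo $3$, so
\[ (\cL\otimes\cL\otimes\cL)(F)\equiv\cL(G)^3 \]
for every integral functional $\cL$. No ramified local zeta integral on $\GSp_6$ needs to be computed. It then remains to know that the $\GL_2$ $L$-values have small valuation, which is proved beforehand in \S\ref{sect:symbols}; and we assemble these results in \S\ref{sect:final}.

\subsection{Relation to other work}

Eisenstein series of the kind used in \S\ref{sect:garrett} are the basis of the $p$-adic triple product $L$-functions of B\"ocherer--Panchishkin \cite{BP} and Hsieh--Yamana \cite{HY}. The functional of \S\ref{sect:functional} is a variant of Hida's \cite{Hid}, and the computation of \S\ref{sect:rankin} is a variant of the Rankin--Shimura formula \cite{Sh76}. The idea of discarding free orbits in the $q$-expansion of a restricted Eisenstein series was used by Ritter and Weiss \cite{RW} for Hilbert modular forms. It is a simple case of Smith theory, whose connection with functoriality is explained in \cite{TV}.

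The non-vanishing of $\GL_2$ $L$-values modulo a prime has been studied by Ash--Stevens \cite{AS} and Kim--Sun \cite{KS}, and results for the towers $p=2,3$ appear in the recent preprint \cite{Cusp}. We claim no novelty for the statement of Theorem \ref{thm:gl2}; we include a proof in order to have it in exactly the form we need.

\section{Preliminaries: Modular forms and periods}

\subsection{Conventions}

Let $v$ be the valuation on $\overline{\QQ}_3$ with $v(3)=1$. The words ``integral'' and ``unit'' refer to $v$, congruences are taken in $\overline{\ZZ}_3$, and $x\sim y$ means that $x$ is a unit multiple of $y$. We let $\cO$ be the ring of integers of a finite extension of $\QQ_3$ containing the coefficients of the $f_i$, and $\varpi$ a uniformiser.

The letter $f=\sum a_nq^n$ denotes any one of the $f_i$, and $N$ its level. We set $\varepsilon_\ell=1$ for primes $\ell\nmid N$, and $\varepsilon_\ell=0$ otherwise. Let $\alpha\in\cO$ be the unit root of $X^2-a_3X+3$. Its reduction is the value at Frobenius of the unique unramified constituent of the residual representation at $3$, so $\alpha\bmod\varpi$ is the same for all three forms.

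Dirichlet characters are taken to be primitive, and $\omega$ is the quadratic character of conductor $3$. We write $\un(x)=\mat1x01$ and $\lo(x)=\mat10x1$. The weight $k$ action of a matrix includes the factor $\det^{k/2}$, and $W_Q$ denotes an Atkin--Lehner operator. Let $M_2(M)\supset S_2(M)$ be the spaces of weight $2$ forms for $\Gamma_0(M)$, and $M_2(M,\cO)\supset S_2(M,\cO)$ the lattices defined by $q$-expansions. We use the bilinear form of the Petersson product,
\[ [g,h]_M=8\pi^2\int_{\Gamma_0(M)\backslash\mathcal H}g(z)\,h(-\bar z)\,\mathrm{d}x\,\mathrm{d}y\qquad(g\in M_2(M),\ h\in S_2(M)). \]

\begin{lemma}\label{lem:noneis}
For every $M\ge1$ there is a prime $\ell\equiv1\bmod 3MN$ such that $a_\ell-\ell-1$ is a unit.
\end{lemma}

\begin{proof}
If not, then by Chebotarev's theorem the Galois group of $\QQ(\mu_{3MN})$ acts unipotently on the residual representation. Its invariants are then a non-zero subrepresentation, hence everything. So the image of the representation is abelian, contradicting irreducibility.
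\end{proof}

For such an $\ell$, the operator $T_\ell-\ell-1$ maps $M_2(M,\cO)$ into $S_2(M,\cO)$. We shall also use the multiplicity one theorem of Mazur, Ribet and Wiles.

\begin{theorem}[{\cite[Theorem 2.1 and its corollaries]{Wil}}]\label{thm:multone}
Let $M$ be prime to $3$, let $\TT$ be the $\cO$-algebra generated by all the Hecke operators on $S_2(M,\cO)$, and let $\fm$ be a maximal ideal whose Galois representation is irreducible. Then $\TT_\fm$ is Gorenstein, and $S_2(M,\cO)_\fm$ and the two eigenspaces $H^1(X_0(M),\cO)^\pm_\fm$ for complex conjugation are free of rank one over $\TT_\fm$.
\end{theorem}

\subsection{Periods}

A \emph{modular symbol} is a function $\varphi$ on pairs of cusps $r,s\in\mathbf{P}^1(\QQ)$ such that $\varphi(r,s)+\varphi(s,t)=\varphi(r,t)$. We abbreviate $\varphi(\infty,r)$ to $\varphi(r)$, and let $\GL_2^+(\QQ)$ act by $(\varphi|g)(r,s)=\varphi(gr,gs)$. Define
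\[ \varphi^\pm(r,s)=\frac{\pi i}{\Omega^\pm}\left(\int_r^sf(z)\,\mathrm{d}z\pm\int_{-r}^{-s}f(z)\,\mathrm{d}z\right), \]
where the periods $\Omega^\pm$ are chosen so that $\varphi^\pm$ induces a primitive element $\delta^\pm$ of $H^1(X_0(N),\cO)$.

Suppose $\ell\equiv1\bmod M$ is prime. We can choose representatives $t_0,\dots,t_\ell$ for the integer matrices of determinant $\ell$, modulo $\SL_2(\ZZ)$ on the left, with all $t_j\equiv1\bmod M$. Then
\begin{equation}\label{eq:cusps}
t_jr\in\Gamma(M)r\qquad\text{for every cusp }r.
\end{equation}
Taking $M=N$, it follows that $(a_\ell-\ell-1)\varphi^\pm$ is $\cO$-valued. So $\varphi^\pm$ is $\cO$-valued by Lemma \ref{lem:noneis}, and it is non-zero modulo $\varpi$.

If $\mu$ is a Dirichlet character of conductor $c$, with Gauss sum $\mathfrak g(\mu)$ and sign $\pm=\mu(-1)$, we set
\[ \Lambda(f,\mu)=\sum_{a\bmod c}\mu(a)\varphi^\pm(a/c)=\frac{\mathfrak g(\mu)}{\Omega^\pm}\sum_{n\ge1}\bar\mu(n)a_nn^{-s}\Big|_{s=1}. \]

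\begin{lemma}\label{lem:period}
There is a constant $\Omega_f\sim\Omega^+\Omega^-$ such that $[g,f]_N/\Omega_f\in\cO$ for all $g\in M_2(N,\cO)$.
\end{lemma}

\begin{proof}
Let $\fm$ be the maximal ideal of $f$ at level $N$, and $H^\pm=H^1(X_0(N),\cO)^\pm_\fm$. The pairing $(x,y)=x\cup W_Ny$ is perfect on $H^+\times H^-$, and the Hecke operators are self-adjoint for it. Put $\Omega_f=[f,f]_N/(\delta^+,\delta^-)$. Computing the cup product as an integral gives $\Omega_f\sim\Omega^+\Omega^-$.

By Lemma \ref{lem:noneis} we may assume $g\in S_2(N,\cO)_\fm$. Let $x$ be a basis of $H^+$ over $\TT_\fm$. There is some $y\in H^-$ with $(Tx,y)=a_1(Tg)$ for all $T\in\TT_\fm$. Extending linearly and taking $T$ to be the idempotent of $f$, we find
\[ \frac{[g,f]_N}{[f,f]_N}=\frac{(x,\delta^-)(\delta^+,y)}{(\delta^+,\delta^-)}.\qedhere \]
\end{proof}

\section{Modular symbols modulo 3}\label{sect:symbols}

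In this section we prove the following result.

\begin{theorem}\label{thm:gl2}
Let $p=2$ or $3$, and let $\mu$ be a Dirichlet character. Then $v(\Lambda(f,\mu\chi))\to0$ as $\chi$ runs through the characters of $p$-power conductor.
\end{theorem}

We fix a sign $\pm$, and write $\bar\varphi$ for the reduction of $\varphi^\pm$. Let $\cS$ be the $\overline{\FF}_3$-span of the translates of $\bar\varphi$ by $\GL_2^+(\QQ)$. Each element of $\cS$ is fixed by a congruence subgroup.

\subsection{Vanishing criteria}

\begin{lemma}\label{lem:boundary}
If $\varphi\in\cS$ and $\varphi(r,\gamma r)=0$ for all cusps $r$ and all $\gamma$ in some $\Gamma(M)$, then $\varphi=0$.
\end{lemma}

\begin{proof}
Write $\varphi=\sum c_i\,\bar\varphi|g_i$ with integer matrices $g_i$, and enlarge $M$ so that each $N\det g_i$ divides it. Take $\ell$ as in Lemma \ref{lem:noneis}, and $t_j$ as in \eqref{eq:cusps}. For each $i$, the matrices $g_it_jg_i^{-1}$ are coset representatives for $T_\ell$ at level $N$. Hence $\sum_j\varphi|t_j=a_\ell\varphi$. On the other hand $\varphi|t_j=\varphi$ by \eqref{eq:cusps}. So $(a_\ell-\ell-1)\varphi=0$.
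\end{proof}

Let $\ell$ be any prime and $R=\ZZ[1/\ell]$. We write $\Gamma_R(M)$ for the kernel of $\SL_2(R)\to\SL_2(R/MR)$, and $\mathcal U_r(M)$ for the group of its unipotent elements fixing the cusp $r$. A theorem of Vaserstein \cite{Vas} (see also \cite{Lie}) states that the group generated by $\un(MR)$ and $\lo(MR)$ contains $\Gamma_R(M^2)$. Conjugating by $\GL_2(\QQ)$, we see that for any two distinct cusps $r,s$, the group generated by $\mathcal U_r(M)$ and $\mathcal U_s(M)$ contains a congruence subgroup of $\SL_2(\ZZ)$.

\begin{lemma}\label{lem:ihara}
Let $\varphi\in\cS$. Each of the following conditions implies that $\varphi=0$.
\begin{enumerate}[(a)]
\item $\varphi$ is fixed by $\mathcal U_r(M)$, for some $r$ and $M$.
\item For some $M$ dividing $\ell-1$, the symbol $\varphi$ is fixed by $\Gamma(M)$, and $\varphi(\kappa)=0$ for all $\kappa\in MR$.
\end{enumerate}
\end{lemma}

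\begin{proof}
On the stabiliser of $\varphi$, the map $\gamma\mapsto\varphi(t,\gamma t)$ is a homomorphism independent of the cusp $t$. In particular, it kills any element with a fixed cusp.

(a) The symbol $\varphi$ is also fixed by $\mathcal U_{\gamma r}(M)$, for any $\gamma\in\SL_2(\ZZ)$ which fixes $\varphi$ and moves $r$. The homomorphism above vanishes on both groups, hence on a congruence subgroup, and Lemma \ref{lem:boundary} applies.

(b) Any $g\in\Gamma_R(M)$ can be written as $\gamma b$, with $\gamma\in\SL_2(\ZZ)$ and $b=\mat{\ell^j}{x}{0}{\ell^{-j}}$, $x\in MR$. Since $\ell\equiv1\bmod M$, we have $\gamma\in\Gamma(M)$. As $b$ preserves $MR$, we get $\varphi(g\cdot0,g\cdot M)=\varphi(b\cdot0,b\cdot M)=0$. Applying this to $g$ and $gu$ shows that $\varphi(g\cdot0,gu\cdot0)=0$ for $u\in\mathcal U_M(M)$, and the same is trivially true for $u\in\mathcal U_0(M)$. Thus $\varphi(0,g\cdot0)=0$ on the group they generate, and we conclude by Lemma \ref{lem:boundary} again.
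\end{proof}

\subsection{Cusps with prime-power denominator}

The next identity is a form of the ``folding lemma'' for continued fractions.

\begin{lemma}\label{lem:fold}
Let $\varphi$ be fixed by $\Gamma(M)$, let $y\in\QQ$ have denominator $d$, and let $\ell$ be a prime. Let $(y_j)$ be a sequence of non-zero elements of $y+Md\ZZ$ which tends to $0$ in $\QQ_\ell$. Then for each $\kappa\in Md^2\ZZ[1/\ell]$ we have
\[ \varphi(\kappa+1/y_j)=\big(\varphi-\varphi|\lo(y)\big)(\kappa)\qquad\text{for all }j\gg0. \]
\end{lemma}

\begin{proof}
The matrix $g=\un(\kappa)\lo(y_j)\un(-\kappa)$ fixes $\kappa$ and sends $\infty$ to $\kappa+1/y_j$. So the left-hand side is $(\varphi-\varphi|g)(\kappa)$. For large $j$, the entries of
\[ g-\lo(y)=\begin{pmatrix}y_j\kappa&-y_j\kappa^2\\y_j-y&-y_j\kappa\end{pmatrix} \]
lie in $Md\ZZ$, and hence $g\in\Gamma(M)\lo(y)$.
\end{proof}

\begin{lemma}\label{lem:allpowers}
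Let $p$ be any prime. If $\varphi\in\cS$ and $\varphi(\kappa)=0$ for all $\kappa\in M\ZZ[1/p]$, for some $M\ge1$, then $\varphi=0$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma(M)$ fixes $\varphi$. Let $D$ be the prime-to-$p$ part of $M$, and let $\varphi'=\varphi|\mat0{-1}10$, which is also fixed by $\Gamma(M)$. Then $\varphi'(x)=\varphi(0,-1/x)$ vanishes whenever $1/x\in D\ZZ[1/p]$, and it depends only on $x$ modulo $M\ZZ$.

Fix $n_0\ge\ord_pM$, put $d=p^{n_0}$ and $y=D/d$, and choose a prime $\ell\equiv1\bmod pMd^2$. Set $y_j=\ell^jy$. We claim that, for each $\kappa\in Md^2\ZZ[1/\ell]$, we have $\varphi'(\kappa+1/y_j)=0$ for $j\gg0$. It suffices to find $n$ with $\kappa+1/y_j\equiv p^n/(D\ell^j)\bmod M\ZZ$, that is,
\[ p^n\equiv p^{n_0}+\kappa D\ell^j\pmod{MD\ell^j}. \]
Choose $J\ge1$ with $p^J\equiv1\bmod D^2$. Modulo $MD$, the congruence holds for every $n\in n_0+J\ZZ_{\ge0}$. The positive powers of $p^J$ are dense in an open subgroup of $\ZZ_\ell^\times$, and $\kappa D\ell^j\to0$ in $\QQ_\ell$. So for large $j$ one such $n$ also satisfies the congruence modulo $\ell^j$, proving the claim.

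By Lemma \ref{lem:fold}, the symbol $\varphi'-\varphi'|\lo(y)$ vanishes on $Md^2\ZZ[1/\ell]$. It is fixed by $\Gamma(Md^2)$, so it is zero by Lemma \ref{lem:ihara}(b). As $n_0$ was arbitrarily large, $\varphi'$ is fixed by $\lo(D\ZZ[1/p])$, and Lemma \ref{lem:ihara}(a) gives $\varphi'=0$.
\end{proof}

\begin{proposition}\label{prop:onepower}
Let $p$ be any prime, $e\ge1$, and $a_0$ an integer prime to $p$. Let $\varphi\in\cS$. Suppose that, for infinitely many $n$, we have $\varphi(a/p^n)=0$ for all $a\equiv a_0\bmod p^e$. Then $\varphi=0$.
\end{proposition}

\begin{proof}
Suppose $\Gamma(M)$ fixes $\varphi$. Choose a prime $\ell\equiv a_0\bmod p^e$, and let $d$ be a power of $\ell$ with $d\equiv a_0\bmod p^e$. Among the given $n$ we can find a sequence $n_0<n_1<\cdots$ along which $p^n$ is constant modulo $Md^2$. Put $y_j=p^{n_j}/d$ and $y=y_0$.

For $\kappa\in Md^2\ZZ[1/p]$ and $j\gg0$, we have $\kappa+1/y_j=a/p^{n_j}$ with $a\equiv a_0\bmod p^e$. So Lemma \ref{lem:fold}, applied with the prime $p$, and Lemma \ref{lem:allpowers} show that $\lo(p^{n_0}/d)$ fixes $\varphi$. Since $\lo(M)$ fixes $\varphi$ and $p\nmid d$, so does $\lo(M/d)$. As $d$ may be an arbitrarily large power of $\ell$, Lemma \ref{lem:ihara}(a) applies.
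\end{proof}

\subsection{Twists}

For $\mu$ of conductor $c$, put $\varphi_\mu=\sum_{b\bmod c}\mu(b)\,\varphi^\pm|\un(b/c)$, and let $\bar\varphi_\mu\in\cS$ be its reduction. We have $\varphi_\mu(-r)=\pm\mu(-1)\varphi_\mu(r)$; and for primes $\ell\nmid c$, the Hecke relation reads
\begin{equation}\label{eq:hecke}
\sum_{j\bmod\ell}\varphi_\mu(r+j/\ell)=a_\ell\bar\mu(\ell)\,\varphi_\mu(\ell r)-\varepsilon_\ell\bar\mu(\ell)^2\,\varphi_\mu(\ell^2r).
\end{equation}

\begin{lemma}\label{lem:twist}
The symbol $\bar\varphi_\mu$ is non-zero. It is not fixed by $\un(1/\ell)$ for any prime $\ell\nmid3c$, and there is no constant $t$ with $\bar\varphi_\mu(r)=t\,\bar\varphi_\mu(3r)$ for all $r$.
\end{lemma}

\begin{proof}
We first check that the last two assertions follow from the first. If $\bar\varphi_\mu(r)$ has period $\ell^{-j}$ with $j\ge1$, then the left side of \eqref{eq:hecke} is $\ell\bar\varphi_\mu(r)$, and the right side has period $\ell^{-j-1}$. So $\un(\ZZ[1/\ell])$ fixes $\bar\varphi_\mu$. Likewise, a relation $\bar\varphi_\mu(r)=t\bar\varphi_\mu(3r)$ implies that $\un(\ZZ[1/3])$ fixes it. In both cases $\bar\varphi_\mu=0$ by Lemma \ref{lem:ihara}(a).

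Suppose $c=3^e>1$ and $\bar\varphi_\mu=0$. Every non-zero ideal of the group algebra of $3^{-e}\ZZ/\ZZ$ over $\overline{\FF}_3$ contains the sum of all the group elements. Iterating \eqref{eq:hecke} for the trivial character therefore gives
\[ 0=\sum_{j\bmod3^e}\bar\varphi(r+j/3^e)=a_3^{e-1}\big(a_3\bar\varphi(3^er)-\bar\varphi(3^{e+1}r)\big). \]
This is impossible, as $a_3$ is a unit and $\bar\varphi\ne0$.

We now add the remaining primes of $c$ one at a time. Let $\mu=\mu'\mu''$, where $\mu''$ has conductor $\ell^e$ with $\ell\ne3$, and $\mu'$ is unramified at $\ell$. Up to a unit, $\bar\varphi_\mu$ is the image of $\bar\varphi_{\mu'}$ under $\sum_b\mu''(b)\un(b/\ell^e)$. On the eigenspace for a faithful character of $\ell^{-e}\ZZ/\ZZ$, this operator acts by a Gauss sum, which is a unit. So if $\bar\varphi_\mu=0$, then $\un(1/\ell)$ fixes $\bar\varphi_{\mu'}$, contrary to the inductive hypothesis.
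\end{proof}

\subsection{Proof of Theorem \ref{thm:gl2}}

We may assume that $\mu$ has conductor $c$ prime to $p$ and takes values in $\cO$, and we may restrict to $\chi$ with $\mu\chi(-1)=\pm1$ equal to our fixed sign. If $\chi$ has conductor $p^n$, then
\begin{equation}\label{eq:twistsum}
\Lambda(f,\mu\chi)\sim\sum_{a\bmod p^n}\chi(a)\,\varphi_\mu(a/p^n),
\end{equation}
and the terms for $a$ and $-a$ are equal.

\subsubsection*{The case $p=3$}
Put $t=\bar\mu(3)/\alpha$. By \eqref{eq:hecke}, the formula
\[ \nu(a+3^n\ZZ_3)=(\alpha\bar\mu(3))^{-n}\big(\varphi_\mu(a/3^n)-t\,\varphi_\mu(a/3^{n-1})\big) \]
defines an $\cO$-valued measure on $1+3\ZZ_3$, namely that of Mazur and Swinnerton-Dyer. For $n\ge2$ we have $\Lambda(f,\mu\chi)\sim\int\chi\,\mathrm{d}\nu$. If $\nu\equiv0\bmod\varpi$, then Proposition \ref{prop:onepower} shows that $\bar\varphi_\mu-t\,\bar\varphi_\mu|\mat3001=0$, contradicting Lemma \ref{lem:twist}. So the power series attached to $\nu$ is not divisible by $\varpi$, and the result follows from the Weierstrass preparation theorem.

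\subsubsection*{The case $p=2$}
We use the trace argument of Washington \cite{Was}. Suppose that \eqref{eq:twistsum} is a non-unit for infinitely many $\chi$. Let $\FF$ be a finite field containing the values of $\bar\varphi_\mu$ and the fourth roots of unity, and let $2^e$ be the $2$-part of $\#\FF^\times$. The degree of $\FF(\chi)/\FF$ is a power of $2$, and a root of unity of $2$-power order which is not in $\FF$ has trace $0$.

Take $n\ge2e$. Then $\chi(x)\in\FF$ exactly when $x\equiv\pm1\bmod2^{n-e}$, and $\chi(1+2^{n-e}b)=\zeta^b$ for a primitive $2^e$-th root of unity $\zeta$. Passing to an infinite subset, we may assume that $\zeta$ does not depend on $\chi$. Multiplying the reduction of the sum in \eqref{eq:twistsum} by any value of $\bar\chi$ and taking the trace, we obtain
\[ \sum_{b\bmod2^e}\zeta^b\,\bar\varphi_\mu\left(\frac a{2^n}+\frac{ab}{2^e}\right)=0\qquad\text{for all odd }a, \]
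for infinitely many $n$. By Proposition \ref{prop:onepower}, we have $\sum_b\zeta^b\,\bar\varphi_\mu|\un(a_0b/2^e)=0$ for every odd $a_0$. So $\bar\varphi_\mu$ has no component in the eigenspace of any faithful character of $2^{-e}\ZZ/\ZZ$. It is therefore fixed by $\un(1/2)$, contradicting Lemma \ref{lem:twist}.\qed

\section{Construction of an integral functional}\label{sect:functional}

Let $\Sigma$ be a finite set of primes containing the divisors of $6N_1N_2N_3$, and let $\Sigma'=\Sigma-\{3\}$. We choose a multiple $M_0$ of $N_1N_2N_3\prod_{\ell\in\Sigma'}\ell^2$ whose prime factors all lie in $\Sigma'$. We shall consider levels
\[ M=3^rM',\qquad r\ge1, \]
where $M'$ is a multiple of $M_0$ with the same prime factors. Note that $[\Gamma_0(M_0):\Gamma_0(M')]=M'/M_0$ is a unit.

Let $h_0=\sum_{(n,M_0)=1}a_nq^n\in S_2(M_0)$, and let
\[ h=h_0(z)-3\alpha^{-1}h_0(3z)=\sum b_nq^n\in S_2(3M_0). \]
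This is a normalised eigenform, with $U_3h=\alpha h$ and $U_\ell h=0$ for $\ell\in\Sigma'$.

\begin{definition}
For $g\in M_2(3^rM')$, we set
\[ \cL_f(g)=\frac{M_0}{\alpha^rM'\Omega_f}\,\big[g,\ h|W_{3^rM_0}\big]_{3^rM'}. \]
\end{definition}

\begin{proposition}\label{prop:functional}
\
\begin{enumerate}[(i)]
\item The value $\cL_f(g)$ is independent of $r$ and $M'$, and $\cL_f(U_3g)=\alpha\cL_f(g)$.
\item The functional $\cL_f$ maps $M_2(M,\cO)$ into $\cO$.
\item The reductions modulo $\varpi$ of $\cL_{f_1},\cL_{f_2},\cL_{f_3}$ span a space of dimension at most one.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Independence of $M'$ is clear. Write $\cL^{(r)}$ for the functional defined using $r$. The adjoint of $U_3$ at level $3^rM'$ is $W_{3^r}U_3W_{3^r}$, and $W_{M_0}$ commutes with $U_3$; so $\cL^{(r)}\circ U_3=\alpha\cL^{(r)}$. The form $h|W_{3^{r+1}M_0}$ is the image of $h|W_{3^rM_0}$ under the degeneracy map $g\mapsto3g(3z)$, whose adjoint is $U_3$. So $\cL^{(r+1)}=\alpha^{-1}\cL^{(r)}\circ U_3$, which agrees with $\cL^{(r)}$ at level $3^rM'$.

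(ii) We first consider, on $M_2(M')$, the functional
\[ \lambda_f(g)=\frac{M_0}{M'\Omega_f}\,\big[g,\ h_0|W_{M_0}\big]_{M'}. \]
The form $h_0|W_{M_0}$ is an $\cO$-linear combination of forms $f(dz)$ with $dN\mid M_0$. The adjoints of the degeneracy maps are, up to units, composites of traces and Atkin--Lehner operators. At levels prime to $3$ these preserve integrality, by the $q$-expansion principle. So $\lambda_f$ is $\cO$-valued on $M_2(M',\cO)$, by Lemma \ref{lem:period}.

Now let $g\in M_2(3M',\cO)$. The traces to level $M'$ of $g|W_3$ and of $g$ are
\[ g_1=g|W_3+U_3g,\qquad g_2=g+U_3(g|W_3). \]
Since $h=h_0-\alpha^{-1}h_0|W_3$, we have
\begin{equation}\label{eq:Llambda}
\alpha\,\cL_f(g)=\lambda_f(g_1)-\alpha^{-1}\lambda_f(g_2).
\end{equation}
This lies in $\cO$ if $g|W_3$ is integral. In general, the identity $g_1|W_3=3g_1(3z)$ gives $(U_3g)|W_3=3g_1(3z)-g$. So if $3^j\,g|W_3$ is integral for some $j\ge1$, then so is $3^{j-1}(U_3g)|W_3$. Hence a sufficiently high power of $U_3$ sends any element of $M_2(M,\cO)$ to a form $g$ of level $3M'$ with both $g$ and $g|W_3$ integral, and (ii) follows from (i).

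(iii) By this last observation and \eqref{eq:Llambda}, and since $\alpha\bmod\varpi$ is the same for all three forms, it suffices to prove the assertion for the $\lambda_{f_i}$. Taking a trace, we may assume $M'=M_0$. Then $\lambda_f\circ T$ is the multiple of $\lambda_f$ by the eigenvalue of $T$ on $h_0$, for every Hecke operator $T$ of level $M_0$. The three forms $h_0$ are congruent modulo $\varpi$, and so define the same maximal ideal $\fm$. By Lemma \ref{lem:noneis} we may restrict to cusp forms. The three reductions then factor through $S_2(M_0,\cO)/\fm$, which is one-dimensional by Theorem \ref{thm:multone}.
\end{proof}

\section{Integral formulae I: products of two Eisenstein series}\label{sect:rankin}

For a Dirichlet character $\mu$ unramified outside $\Sigma$, we write $\mu^\Sigma(n)$ for $\mu(n)$ if $n$ is prime to $\Sigma$, and for $0$ otherwise. We put $\sigma_\mu(n)=\sum_{d\mid n}\mu^\Sigma(d)$, and
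\[ \Lambda^\Sigma(f,\mu)=\Lambda(f,\mu)\cdot\big(1-\alpha\bar\mu(3)\big)\big(1-\alpha^{-1}\bar\mu(3)\big)\prod_{\ell\in\Sigma'}\left(1-\frac{a_\ell\bar\mu(\ell)}{\ell}+\frac{\varepsilon_\ell\bar\mu(\ell)^2}{\ell}\right). \]

\begin{corollary}\label{cor:gl2}
Theorem \ref{thm:gl2} also holds with $\Lambda^\Sigma$ in place of $\Lambda$.
\end{corollary}

\begin{proof}
The extra factor at $p$ is eventually $1$. The factor at $\ell\ne p$ is a fixed integral polynomial, with constant term $1$, evaluated at $\bar\chi(\ell)$. This is a root of unity whose order is a power of $p$ tending to infinity, so the valuation of the factor tends to $0$.
\end{proof}

Let $\mu_1,\mu_2$ be characters of opposite signs, unramified outside $\Sigma$, and put $\theta=\bar\mu_1\bar\mu_2$. Let $Q_i$ be the least common multiple of the conductor of $\mu_i$ and the primes in $\Sigma$. We choose $M_0$ divisible by the prime-to-$3$ part of $Q_1Q_2$, and write
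\[ 3^rM_0=mQ_1Q_2,\qquad3\nmid m. \]
Consider the weight one Eisenstein series (see \cite[\S7.2]{Miy})
\[ E_1=\sum_{a,b\ge1}\mu_1^\Sigma(a)\mu_2^\Sigma(b)\,q^{ab},\qquad E_2=\tfrac12L^\Sigma(\theta,0)+\sum_{n\ge1}\sigma_\theta(n)\,q^n. \]
Both have level dividing $Q_1Q_2$, and their characters are $\bar\theta$ and $\theta$. We define
\[ G=U_3\big(E_1(mz)E_2(z)\big)\in M_2(3^rM_0). \]
The exponents occurring in $E_1(mz)$ are prime to $3$, so the constant term of $E_2$ does not contribute to $G$. Thus $G$ has the integral coefficients
\begin{equation}\label{eq:G}
a_n(G)=\sum_{\substack{u_1+u_2=3n\\u_1,u_2\ge1,\ m\mid u_1}}\mu_1^\Sigma(u_1/m)\,\sigma_{\bar\mu_1\mu_2}(u_1)\,\sigma_{\bar\mu_1\bar\mu_2}(u_2).
\end{equation}

\begin{proposition}\label{prop:rankin}
We have $\cL_f(G)\sim\Lambda^\Sigma(f,\mu_1)\,\Lambda^\Sigma(f,\mu_2)$.
\end{proposition}

\begin{proof}
Put $M=3^rM_0$, and let $\doteq$ denote equality up to a root of unity. By Proposition \ref{prop:functional}(i), we have $\cL_f(G)\sim I/\Omega_f$, where $I=[(E_1(mz)E_2)|W_M,h]_M$.

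Let $\hat\mu_i(n)=\sum_{a\bmod Q_i}\mu_i^\Sigma(a)e^{2\pi\sqrt{-1}\,an/Q_i}$. The standard transformation formulae for Eisenstein series give
\begin{align*}
E_1(mz)|W_M&\doteq M^{-1/2}\Big(\text{const.}+\sum_{a,b\ge1}\hat\mu_1(a)\hat\mu_2(b)\,q^{ab}\Big),\\
E_2|W_M&\doteq\frac{M^{1/2}}{4\pi}\sum_{\substack{c\in M\ZZ,\ d\in\ZZ\\(d,M)=1}}\frac{\theta(d)\,y^s}{(cz+d)|cz+d|^{2s}}\bigg|_{s=0}.
\end{align*}
Unfolding the second series, we obtain
\[ I\doteq L^\Sigma(\theta,1+2s)\sum_{a,b\ge1}\frac{\hat\mu_1(a)\hat\mu_2(b)\,b_{ab}}{(ab)^{1+s}}\bigg|_{s=0}. \]
Here the numerical constant is $8\pi^2\cdot2\cdot(4\pi)^{-2}=1$. We have $b_nb_{n'}=\sum d\,b_{nn'/d^2}$, where $d$ runs over the common divisors of $n,n'$ prime to $\Sigma$; and $\hat\mu_i(dn)=\bar\mu_i(d)\hat\mu_i(n)$ for such $d$. Hence
\[ I\doteq D_1(1)D_2(1),\qquad D_i(s)=\sum_{n\ge1}\hat\mu_i(n)b_nn^{-s}. \]

By the Chinese remainder theorem, $\hat\mu_i(n)$ is a fixed root of unity times $\mathfrak g(\mu_i)\bar\mu_i(n)\prod_\ell c_\ell(n)$. The product is over the $\ell\in\Sigma$ at which $\mu_i$ is unramified, and $c_\ell(n)$ is $\ell-1$ if $\ell\mid n$ and $-1$ otherwise. So $D_i(s)/\mathfrak g(\mu_i)$ is an Euler product. Its factors outside $\Sigma$ are those of $\sum\bar\mu_i(n)a_nn^{-s}$, and its factors at $\Sigma'$ are $\pm1$. Its factor at $3$ is $\pm(1-3\alpha X)/(1-\alpha X)$, where $X=\bar\mu_i(3)3^{-s}$. It follows that $D_i(1)\doteq\Omega^{\mu_i(-1)}\Lambda^\Sigma(f,\mu_i)$. Since the two signs are opposite and $\Omega_f\sim\Omega^+\Omega^-$, we are done.
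\end{proof}

\section{Integral formulae II: the triple product}\label{sect:garrett}

\subsection{Siegel series}

Let $\cT$ be the lattice of half-integral symmetric $3\times3$ matrices, that is, of integral ternary quadratic forms. For $T\in\cT$ non-singular and $\ell$ an odd prime, the Siegel series of $T$ at $\ell$, as a polynomial in $X=\ell^{-s}$, has the form
\[ (1-X)(1-\ell^2X^2)\,P_{T,\ell}(\ell^2X). \]
We shall use Kitaoka's formula for it \cite{Kit} (see also \cite{CY}). If $L$ is the quadratic $\ZZ_\ell$-lattice defined by $T$, then
\begin{equation}\label{eq:kitaoka}
P_{T,\ell}(Y)=\sum_{L'\supseteq L}Y^{2\,\mathrm{length}(L'/L)}\,\gamma(L',Y),
\end{equation}
where $L'$ runs over the lattices on which the form is integral. Writing $t$ for the dimension of the radical of $L'/\ell L'$, the weights are
\[
\begin{array}{c|cccc}
t&0&1&2&3\\ \hline
\rule{0pt}{2.5ex}\gamma(L',Y)&1&1+\eta Y&1-Y^2&(1+\ell Y)(1-Y^2)
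\end{array}
\]
where $\eta=1$ if the non-degenerate quotient of $L'/\ell L'$ is a split plane, and $\eta=-1$ otherwise. In particular $P_{T,\ell}\in\ZZ[Y]$.

\subsection{The Eisenstein series}

Let $\chi$ be a Dirichlet character unramified outside $\Sigma$. We also view it as a character of $\ZZ_\Sigma^\times$, where $\ZZ_\Sigma=\prod_{\ell\in\Sigma}\ZZ_\ell$. Set
\[ A_\chi(T)=\prod_{\ell\notin\Sigma}P_{T,\ell}\big(\chi(\ell)^2\big). \]

\begin{definition}\label{def:adm}
A locally constant function $\Phi:\cT\otimes\ZZ_\Sigma\to\CC$ is \emph{admissible} for $\chi$ if
\begin{enumerate}[(a)]
\item $\Phi(\nu\,dTd)=\bar\chi(\nu^3\det d^2)\,\Phi(T)$ for all $\nu\in\ZZ_\Sigma^\times$ and all diagonal $d\in\GL_3(\ZZ_\Sigma)$;
\item $\Phi(T)=0$ unless $\det T$ is a unit at $3$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:garrett}
Let $\Phi$ be admissible for $\chi$. Then for some $M$ with prime factors in $\Sigma$, the series
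\[ F=\sum_{T\in\cT,\ T>0}\Phi(T)A_\chi(T)\,q_1^{T_{11}}q_2^{T_{22}}q_3^{T_{33}} \]
lies in $M_2(M)^{\otimes3}$. If $(\cL_{f_1}\otimes\cL_{f_2}\otimes\cL_{f_3})(F)\ne0$, then $L(f_1\times f_2\times f_3\otimes\chi,2)\ne0$.
\end{proposition}

\begin{proof}
Let $\chi_\AA$ be the idele class character which takes the value $\chi(\ell)$ on a uniformiser at $\ell\notin\Sigma$. Its restriction to $\ZZ_\Sigma^\times$ is $\bar\chi$. We consider functions $\Psi_s$ on $\GSp_6(\AA)$ satisfying
\[ \Psi_s\left(\mat a*0dg\right)=\chi_\AA\left(\tfrac{\det a}{\det d}\right)\left|\tfrac{\det a}{\det d}\right|^{1+s}\Psi_s(g). \]
At finite primes outside $\Sigma$ we take the normalised spherical vector. At $\infty$ we take the vector of weight $2$, given on $\Sp_6(\RR)$ by $\det(ci+d)^{-2}|\det(ci+d)|^{-2s}$. At $\Sigma$ we take the section supported on the big Bruhat cell such that $X\mapsto\Psi_s\left(\mat0{-1}1X\right)$ has Fourier transform $\Phi$ (extended by zero). Let $\mathcal E(g,s)$ be the associated Eisenstein series, multiplied by $L^\Sigma(\chi^2,2+2s)L^\Sigma(\chi^4,2+4s)$. It is holomorphic at $s=0$, which lies on the unitary axis.

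\emph{Fourier expansion.} For $g\in\Sp_6(\RR)$, only the big cell contributes to $\mathcal E(g,s)$. So every Fourier coefficient is a product of local integrals, and the factor at $\Sigma$ is $\Phi(T)$. By condition (b), the singular coefficients vanish identically. For non-singular $T$, the primes outside $\Sigma$ contribute $A_\chi(T)$ at $s=0$ if $T\in\cT$, and $0$ otherwise. The archimedean factor is Shimura's function $\xi(Y,T;2+s,s)$, where $Y$ is the imaginary part of the variable $Z$. By \cite[Theorem 4.2 and (1.23)]{Sh82}, its value at $s=0$ is zero unless $T>0$, in which case it is $Ce^{-2\pi\tr(TY)}$ for an absolute constant $C\ne0$. Thus $\mathcal E(g,0)$ corresponds to the holomorphic weight $2$ form $C\sum_{T>0}\Phi(T)A_\chi(T)e^{2\pi i\tr(TZ)}$, whose restriction to diagonal $Z$ is $CF$.

\emph{Level.} Let $H\subset\GSp_6$ be the group of triples in $\GL_2^3$ with equal determinants. The section at $\Sigma$ is fixed by the integral upper unipotent elements of $H$, as $\Phi$ is supported on $\cT\otimes\ZZ_\Sigma$. Translation by a diagonal element $\mat a00d$ of $H(\ZZ_\Sigma)$ replaces $\Phi(T)$ by $\chi_\AA(\det d/\det a)\Phi(d^{-1}Ta)$, and this equals $\Phi(T)$ by condition (a). The section is also smooth. It is therefore fixed by $K=H(\AA_{\mathrm f})\cap K_0(M)^3$ for some $M$ as in \S\ref{sect:functional}, and $F\in M_2(M)^{\otimes3}$.

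\emph{The integral.} Let $\pi_i$ be the unitary automorphic representation generated by $f_i$. It is stable under complex conjugation, and $\cL_{f_i}$ is the pairing with a linear combination of forms $f_i(dz)$. Since $H(\AA)=H(\QQ)H(\RR)^+K$, the number $(\cL_{f_1}\otimes\cL_{f_2}\otimes\cL_{f_3})(F)$ is the value at $s=0$ of
\[ \int_{\AA^\times H(\QQ)\backslash H(\AA)}\mathcal E(g,s)\,\phi(g)\,\mathrm{d}g \]
for some $\phi\in\pi_1\otimes\pi_2\otimes\pi_3$ which is spherical outside $\Sigma$. By the formula of Garrett \cite{Gar} and Piatetski-Shapiro--Rallis \cite{PSR}, this integral equals
\[ L^\Sigma(\pi_1\times\pi_2\times\pi_3\otimes\chi_\AA,\tfrac12+s)\cdot Z(s), \]
where $Z(s)$ is a finite sum of products of local zeta integrals at $\Sigma\cup\{\infty\}$. The $\pi_i$ are everywhere tempered and $\chi_\AA$ is unitary, so these local integrals converge absolutely near $s=0$ \cite[Lemma 2.1]{Ike}. Hence $Z(s)$ is holomorphic there, and if the integral is non-zero at $s=0$, so is the partial $L$-function. Finally, the omitted Euler factors are finite and non-zero at the centre, again by temperedness.
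\end{proof}

\section{A congruence between Eisenstein series}\label{sect:congruence}

Let $\tau$ be the cyclic permutation of the three coordinates. The quadratic forms fixed by $\tau$ are the \emph{circulant} forms
\[ T(n,k)=n(x^2+y^2+z^2)+k(xy+yz+zx). \]
For such a form we write
\[ u_1=n+k,\qquad u_2=2n-k, \]
so that $u_1+u_2=3n$ and $\det T=u_1u_2^2/4$. It is positive definite if and only if $u_1,u_2>0$.

\subsection{Primes outside $\Sigma$}

\begin{lemma}\label{lem:siegel}
If $T\in\cT$ is circulant and positive definite, then
\[ A_\chi(T)\equiv\sigma_{\omega\chi^2}(u_1)\,\sigma_{\omega\chi^4}(u_2)\pmod3. \]
\end{lemma}

\begin{proof}
Let $\ell\notin\Sigma$, and put $\eta=\omega(\ell)$ and $e_i=\ord_\ell u_i$. The isometry $\tau$ permutes the lattices $L'$ in \eqref{eq:kitaoka} and preserves their contributions. So modulo $3$ we need only count the $\tau$-stable ones.

As $\ell\nmid6$, we have $L=L_1\perp L_2$. Here $L_1=L^\tau$ has rank one and form $3u_1x^2$, while $L_2$ is free of rank one over $\mathfrak o=\ZZ_\ell[\tau]/(\tau^2+\tau+1)$, with form $u_2$ times the norm. The $\tau$-stable integral lattices containing $L$ are therefore
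\[ L'=\ell^{-i}L_1\perp\mathfrak a^{-1}L_2, \]
where $0\le2i\le e_1$, and $\mathfrak a\subseteq\mathfrak o$ is an ideal of index $\ell^j$ with $j\le e_2$. The number of such ideals is $r(j)=1+\eta+\dots+\eta^j$.

The first summand contributes $1$ to $t$ if $2i<e_1$, the second contributes $2$ if $j<e_2$, and otherwise they contribute $0$. The norm form is split if and only if $\eta=1$. Since $\ell\equiv\eta\bmod3$, the weight $\gamma(L',Y)$ is in all four cases congruent to the product of a factor $1+\eta Y$, present when $2i<e_1$, and a factor $1-Y^2$, present when $j<e_2$. So the sum factorises. The sum over $i$ is $\sum_{i=0}^{e_1}(\eta Y)^i$, and the sum over $\mathfrak a$ is
\[ (1-Y^2)\sum_{j<e_2}r(j)Y^{2j}+r(e_2)Y^{2e_2}=\sum_{j=0}^{e_2}(\eta Y^2)^j. \]
Setting $Y=\chi(\ell)^2$ and multiplying over $\ell$ gives the result.
\end{proof}

\subsection{Primes in $\Sigma$}

\begin{lemma}\label{lem:Phi}
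Let $m\ge1$ have all its prime factors in $\Sigma'$. There is a $\tau$-invariant function $\Phi$, admissible for $\chi$ and with integral values, whose restriction to the circulant forms over $\ZZ_\Sigma$ is
\begin{equation}\label{eq:Phi}
\Phi(T(n,k))=\begin{cases}\bar\chi(u_1/m)^3&\text{if }u_1\in m\ZZ_\Sigma^\times,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of circulant forms over $\ZZ_\Sigma$. Let $\mathcal K$ be the compact group of pairs $(\nu,d)$ as in Definition \ref{def:adm}, acting by $T\mapsto\nu\,dTd$.

Suppose that $T$ and $T'=\nu\,dTd$ both lie in $\mathcal C$, and that $u_1(T)\in m\ZZ_\Sigma^\times$. We argue at each $\ell\in\Sigma$ separately. If $k\ne0$, then the off-diagonal entries force $d_1=d_2=d_3$. If $k=0$, then $n\ne0$, and the diagonal entries force $d_1^2=d_2^2=d_3^2$. In either case $T'=\nu'T$, where $\nu'=\nu d_1^2$ satisfies $\nu'^3=\nu^3\det d^2$.

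So \eqref{eq:Phi} extends uniquely to a function on the compact set $\mathcal K\mathcal C$ satisfying condition (a). This extension is $\tau$-invariant, by uniqueness. It is continuous, because $\mathcal K\times\mathcal C\to\mathcal K\mathcal C$ is a quotient map. As it takes finitely many values, it depends only on $T$ modulo some integer $D$, which we take divisible by $3$.

We now define $\Phi(T)=\Phi(T')$ if $T\equiv T'\bmod D$ for some $T'\in\mathcal K\mathcal C$, and $\Phi(T)=0$ if there is no such $T'$. This preserves (a) and $\tau$-invariance. For (b), note that if $u_1$ is a unit at $3$, then so are $u_2=3n-u_1$ and $\det T$.
\end{proof}

\subsection{The congruence}

Let $\psi$ be a Dirichlet character, unramified outside $\Sigma$, such that $\psi^3\equiv\chi\bmod\varpi$ on $\ZZ_\Sigma^\times$. We apply \S\ref{sect:rankin} to the characters
\[ \mu_1=\bar\psi^3,\qquad\mu_2=\omega\bar\psi, \]
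which have opposite signs. This gives integers $M_0$ and $m$, and a form $G$. We take $\Phi$ as in Lemma \ref{lem:Phi} for this $m$, and let $F$ be the series of Proposition \ref{prop:garrett}. Choose $M$ as in \S\ref{sect:functional} to be a common level for $F$ and $G$.

\begin{theorem}\label{thm:congruence}
Let $\cL_1,\cL_2,\cL_3:M_2(M,\cO)\to\cO$ be linear functionals which are congruent modulo $\varpi$. Then
\[ (\cL_1\otimes\cL_2\otimes\cL_3)(F)\equiv\cL_1(G)^3\pmod\varpi. \]
\end{theorem}

\begin{proof}
The coefficients $c(n_1,n_2,n_3)$ of $F$ are integral, and invariant under cyclic permutation. In the finite sum defining $c(n,n,n)$, the non-circulant $T$ fall into $\tau$-orbits of size $3$, on which $\Phi A_\chi$ is constant. So Lemmas \ref{lem:siegel} and \ref{lem:Phi} give
\[ c(n,n,n)\equiv\sum_{\substack{u_1+u_2=3n\\u_1,u_2\ge1,\ m\mid u_1}}\bar\chi^\Sigma(u_1/m)^3\,\sigma_{\omega\chi^2}(u_1)\,\sigma_{\omega\chi^4}(u_2)\pmod3. \]
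We have $\bar\mu_1\mu_2=\omega\psi^2$ and $\bar\mu_1\bar\mu_2=\omega\psi^4$. Since cubing is additive modulo $3$, comparison with \eqref{eq:G} shows that
\[ c(n,n,n)\equiv a_n(G)^3\pmod\varpi. \]

For large $B$, the map $(a_0,\dots,a_B):M_2(M,\cO)\to\cO^{B+1}$ is injective modulo $\varpi$, and hence split. So every $\cO$-valued functional is a finite $\cO$-linear combination of the $a_n$. In particular, a tensor product of three such functionals takes an integral value on $F$, and we may assume $\cL_1=\cL_2=\cL_3=\sum x_na_n$ with $x_n\in\cO$. Discarding free orbits once more, we find
\[ \sum_{n_1,n_2,n_3}x_{n_1}x_{n_2}x_{n_3}\,c(n_1,n_2,n_3)\equiv\sum_nx_n^3\,c(n,n,n)\equiv\Big(\sum_nx_na_n(G)\Big)^3\pmod\varpi.\qedhere \]
\end{proof}

\section{Proofs of the main theorems}\label{sect:final}

\subsection{A non-vanishing criterion}

\begin{theorem}\label{thm:criterion}
Let $\chi$ and $\psi$ be Dirichlet characters, unramified outside $\Sigma$, with $\psi^3\equiv\chi\bmod\varpi$ on $\ZZ_\Sigma^\times$. Suppose that
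\[ v\big(\Lambda^\Sigma(f_i,\bar\psi^3)\,\Lambda^\Sigma(f_i,\omega\bar\psi)\big)<\tfrac13v(\varpi)\qquad\text{for }i=1,2,3. \]
Then $L(f_1\times f_2\times f_3\otimes\chi,2)\ne0$.
\end{theorem}

\begin{proof}
Take $F$ and $G$ as in Theorem \ref{thm:congruence}. By Proposition \ref{prop:rankin}, we have $v(\cL_{f_i}(G))<\tfrac13v(\varpi)$ for each $i$. As $G$ is integral, none of the $\cL_{f_i}$ is zero modulo $\varpi$. By Proposition \ref{prop:functional}(iii), they become congruent modulo $\varpi$ after rescaling by elements of $\cO^\times$. So Theorem \ref{thm:congruence} shows that $(\cL_{f_1}\otimes\cL_{f_2}\otimes\cL_{f_3})(F)$ is congruent to a unit multiple of $\cL_{f_1}(G)^3$, which is non-zero modulo $\varpi$. We conclude by Proposition \ref{prop:garrett}.
\end{proof}

\subsection{Cyclotomic towers}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Enlarge $\Sigma$ so that $\chi_0$ is unramified outside it, and $\cO$ so that it contains the values of $\chi_0$. Then $\chi_0$ is congruent modulo $\varpi$ to its prime-to-$3$ part, which is the cube of one of its own powers $\psi_0$.

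The group $\ZZ_p^\times$ has no $3$-torsion, so each character $\chi$ of $p$-power conductor has a cube root $\psi$ of $p$-power conductor. Distinct $\chi$ give distinct $\psi$. By Corollary \ref{cor:gl2}, the valuations of
\[ \Lambda^\Sigma(f_i,\bar\psi_0^3\bar\chi)\qquad\text{and}\qquad\Lambda^\Sigma(f_i,\omega\bar\psi_0\bar\psi) \]
tend to $0$ as $\chi$ varies. Since $\varpi$ does not depend on $\chi$, Theorem \ref{thm:criterion} applies to the pair $(\chi_0\chi,\psi_0\psi)$ for all but finitely many $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $f$ be the newform attached to $E$. The representation $E[3]$ is odd and irreducible, hence absolutely irreducible. So Hypothesis \ref{hyp} holds with $f_1=f_2=f_3=f$. For any Dirichlet character $\mu$ we have
\[ L(f\times f\times f\otimes\mu,s)=L(\Sym^3E\otimes\mu,s)\,L(E\otimes\mu,s-1)^2. \]
The last factor is entire, so the result follows from Theorem \ref{thm:A}.
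\end{proof}

\begin{remark}\label{rmk:largep}
The restriction on $p$ comes only from Theorem \ref{thm:gl2}, since the tame part of $\chi$ can always be absorbed into $\chi_0$. In the proof of that theorem we used that $\pm1$ are the only roots of unity in $\ZZ_p$. For $p\ge5$, its statement is the expected analogue for modular forms of Washington's theorem \cite{Was}, which we have not been able to prove. If it holds for a prime $p$, then so do Theorems \ref{thm:A} and \ref{thm:B}.
\end{remark}

\end{document}
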